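# The Impact of Interaction in Submodular Welfare Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** When $m$ items are divided among bidders with private submodular valuations, a greedy algorithm obtains half of the optimal welfare but needs one round of communication per item. This work asks what can be obtained in only $r$ rounds of simultaneous, polynomial-length messages. The best known multi-round protocol loses a factor of about $m^{1/(r+1)}$ and makes no use of submodularity. We give a protocol that loses $m^{1/(3r+2)}$, up to logarithmic factors. For every fixed $r$, this is polynomially better than any protocol can be for the larger class of XOS valuations. We also show that a loss of about $m^{1/(4r+1)}$ is unavoidable, even for matroid rank valuations. The two exponents agree for one round and are always within a factor $4/3$ of each other.

## I. Introduction

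Dividing resources among agents with diminishing returns is a basic problem in auctions, task assignment and sensing. A greedy algorithm obtains $1/2$ of the optimal welfare [9], and a more elaborate one obtains $1-1/e$ [11]. Both consult the agents many times. Collecting all valuations in advance is not an alternative, since a valuation can take exponentially many bits to describe.

Several works have therefore measured the cost of limiting interaction. Dobzinski, Nisan and Oren [6] introduced the model used here. For subadditive bidders they give an $r$-round protocol with approximation ratio $\tilde O(r\,m^{1/(r+1)})$ and a one-round protocol with ratio $\tilde O(m^{1/3})$. They also show that one round loses $m^{1/4-\epsilon}$ for XOS bidders. They ask what ratio is achievable in one round for submodular or gross substitutes bidders, and what lower bounds hold for more rounds.

Assadi [2], building on the round elimination method of Alon, Nisan, Raz and Weinstein [1], answers the second question for XOS bidders: estimating the optimal welfare in $r$ rounds loses $m^{1/(2r+1)-\epsilon}$. An allocation can be evaluated in one more round, so finding one loses $m^{1/(2r+3)-\epsilon}$. These hard valuations are not submodular. For matroid rank bidders, Dobzinski, Ron and Vondrák [7] prove a polynomial lower bound, with a small exponent, on deterministic one-round protocols. None of these results says whether submodularity improves the tradeoff between rounds and welfare.

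Our approach has a parallel in the work of Grimsman, Ali, Hespanha and Marden [8] on a different problem, the greedy algorithm on an information graph. They bound the optimum by the value of a reference set plus a sum of marginal contributions. The marginals telescope inside each clique of the graph, and a fractional cover combines the cliques. Our accounting concerns a single bidder. The marginals telescope over independent samples of its low-value bundles, and weighted covers are carried from one round to the next.

The paper makes two contributions:

1. Theorem 1 gives an $r$-round protocol that loses $m^{1/(3r+2)}$, up to logarithmic factors. This beats the XOS lower bounds for every fixed $r$, so submodularity does improve the tradeoff.
2. Theorem 2 shows that every $r$-round protocol loses $m^{1/(4r+1)}$, up to logarithmic factors and a factor $r$. Hence $\Theta(\log m/\log\log m)$ rounds are necessary and sufficient for a polylogarithmic loss.

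For $r\ge2$ the exponents do not match, and we leave that gap open. After describing the model, we treat the two theorems in turn.

## II. Model

Let $M$ be a set of $m\ge2$ items. A *valuation* is a function $f:2^M\to\mathbb R_{\ge0}$ that is

- *normalized*: $f(\emptyset)=0$;
- *monotone*: $f(A)\le f(B)$ whenever $A\subseteq B$;
- *submodular*: $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$.

We write $f(X\mid T)=f(X\cup T)-f(T)$. Each of $n$ bidders has a private valuation $f_i$ with integer values at most $2^b$. The goal is to find disjoint bundles $x_1,\dots,x_n$ maximizing the *welfare* $\sum_i f_i(x_i)$. The maximum is denoted $\mathrm{OPT}$. Every valuation in our sense is XOS, that is, a maximum of nonnegative additive functions. Logarithms are in base 2.

**Example 1 (Target coverage).** Each item is a sensor, and $f_i(S)$ is the total weight of bidder $i$'s targets seen by the sensors in $S$.

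**Example 2 (Matroid rank).** Call a valuation $h$ *unit* if $h(S)\le|S|$ for all $S$, and call a set $O$ *free* if $h(O)=|O|$. Subsets of free sets are free. The integer-valued unit valuations are the matroid rank functions, and they satisfy the gross substitutes condition.

We use two standard operations [10]. The minimum of a valuation and a nonnegative constant is a valuation. Also, any valuation $F$ yields a unit valuation
$$h(S)=\min_{X\subseteq S}\big(F(X)+|S\setminus X|\big).\tag{1}$$
Here $h\le F$, and $O$ is free for $h$ if $F(X)\ge|X|$ for all $X\subseteq O$.

## III. Protocols with Limited Interaction

In each round of an *$r$-round protocol*, all bidders simultaneously write $\ell$ bits on a blackboard. A message may depend on the bidder's valuation, earlier rounds and random bits. After round $r$, a planner chooses an allocation from the blackboard and random bits. The *efficiency* of a protocol $\Pi$ is
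$$\gamma(\Pi)=\inf_{f_1,\dots,f_n}\frac{\mathbb E[\text{welfare of }\Pi]}{\mathrm{OPT}},$$
and its approximation ratio is $1/\gamma(\Pi)$. Only communication is restricted: computation is unlimited, and bidders follow the protocol. The planner need not know the welfare of its allocation, a distinction studied in [4].

## IV. Efficiency Guarantee

This section constructs the protocol. We first introduce the quantities it tracks, and then state and prove its guarantee.

### A. Preliminaries

Fix a unit valuation $h$. The *span* of $T$ and the *surplus* of $F$ given $T$ are
$$\mathrm{sp}_\eta(T)=\{e:h(e\mid T)\le\eta\},\qquad d_\eta(F\mid T)=\max_{X\subseteq F}\big(h(X\mid T)-\eta|X|\big).$$
Write $\mathrm{sp}=\mathrm{sp}_{1/2}$. Surplus is nonnegative, nondecreasing in $F$, and nonincreasing in $T$ and $\eta$.

Let $O$ be free, let $\eta\le1/2$, and let $X$ be the part of $O$ lying in disjoint sets $F_1,F_2,\dots$. Then
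$$|X|=h(X)\le h(T)+\sum_s h(X\cap F_s\mid T)\le h(T)+\sum_s d_\eta(F_s\mid T)+|X|/2.\tag{2}$$
In particular, $|O\cap\mathrm{sp}(T)|\le2h(T)$.

**Definition 1.** A *cover* of $S$ in the *context* $(T,\eta)$ is a partition of $S$ into pieces $F$. Each piece has a *rank* $\rho_F\ge d_\eta(F\mid T)$ and a *cost* $\Gamma_F\in(0,\infty]$, and $\sum_F\rho_F/\Gamma_F\le1$. We write $\rho(e)$ and $\Gamma(e)$ for the rank and cost of the piece containing $e$.

A cover remains valid when $S$ shrinks or when $T$ and $\eta$ grow. Pieces of cost at most $\Gamma$ have total rank at most $\Gamma$. So for $\eta\le1/2$ and free $O$, (2) gives
$$|\{e\in O\cap S:\Gamma(e)\le\Gamma\}|\le2h(T)+2\Gamma.\tag{3}$$

A *reservation* $(P,q)$ is a random set $X$ containing each item of $P$ independently with probability $q$, called its *rate*. Its *value* is $v=\mathbb E\,h(X)$. Order the items. Telescoping gives $v=q\sum_{e\in P}\mathbb E\,h(e\mid X_{<e})$, so by submodularity
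$$v\ge q\,h(P)\qquad\text{and}\qquad v\ge q\sum_{e\in P}\mathbb E\,h(e\mid X).\tag{4}$$
Thus $\mathbb E|P\setminus\mathrm{sp}(X)|\le2v/q$. By Markov's inequality, some outcome $Y$ satisfies
$$h(Y)\le3v\qquad\text{and}\qquad|P\setminus\mathrm{sp}(Y)|\le6v/q.\tag{5}$$

### B. Result

**Theorem 1.** *For every fixed $r\ge1$ there are a constant $c_r>0$ and an $r$-round protocol $\Pi$, with messages of length polynomial in $m$ and $b$, such that for any number of bidders*
$$\gamma(\Pi)\ge\frac{c_r}{m^{1/(3r+2)}\log^{2r+3}m}.$$

The proof is in Section IV-D, and we outline it here. Each bidder sends tests that recognize its low-value bundles. If no test accepts a large part of the available items, a random sample of them must be valuable. Otherwise the bidder restricts attention to the accepted sets. If these are small, few items remain in question. If they are large, telescoping shows that they have cheap covers by pieces of smaller rank. One inequality combines these two kinds of progress over all rounds.

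### C. Examples

**Example 3.** The table lists exponents of $m$ in the approximation ratio.

| Rounds | Protocols of [6] | XOS lower bound [2], [6] | Theorem 1 | Theorem 2 (lower bound) |
|---|---|---|---|---|
| 1 | 1/3 | 1/4 | 1/5 | 1/5 |
| 2 | 1/3 | 1/7 | 1/8 | 1/9 |
| 3 | 1/4 | 1/9 | 1/11 | 1/13 |

The protocol of [6] needs seven rounds to reach the exponent that Theorem 1 reaches in two.

### D. Proof for Theorem 1

Constants in this proof may depend on $r$.

**Reduction to unit valuations.** Let $V$ be the largest value of any bidder for a single item. We may assume $V>0$. Order each bundle of an optimal allocation, and weight each item by its marginal contribution in that order. A subset of a bundle is worth at least its weight. Items of weight below $V/(2m)$ contribute at most $\mathrm{OPT}/2$.

Group the other items by weight, and then the bidders by their number of items in a group, both in powers of two. This gives powers of two $\sigma\in(V/(4m),V]$ and $a\le m$, both at least 1, a set $I$ of *winners*, and disjoint sets $O_i$ of size $a$ for $i\in I$, such that
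$$f_i(X)\ge\sigma|X|\ \text{ for }X\subseteq O_i,\qquad\sigma a|I|=\Omega(\mathrm{OPT}/\log^2m).$$
Let $h_i$ be obtained by applying (1) to $f_i/\sigma$ and truncating at $a$. Then $h_i\le f_i/\sigma$, and $O_i$ is free for $h_i$.

The bidders run one copy of the protocol below for each pair $(\sigma,a)$ of powers of two with $1\le\sigma\le2^b$ and $1\le a\le m$. They also report their largest single-item values. The planner uses a random one of the $O(\log^2m)$ copies consistent with $V$. We analyze the correct copy.

Set
$$Q=(r+1)^r,\qquad\varepsilon=\frac1{4Q},\qquad\theta=\frac1{4rQ\lceil\log m\rceil}.$$
Let $\omega$ and $g$ be the least powers of two with $\omega\ge c_1\log^rm$ and $g^{3r+2}>c_2\omega^2m$, for sufficiently large constants $c_1,c_2$. In particular, we may assume $g>18$ and $g\theta\ge2$. Put $v^*=a/(\omega g)$.

Call $L$ *$u$-low* if $L\subseteq\mathrm{sp}_\theta(X)$ for some $X$ with $h(X)\le u$. Fix one such $X$ as the *core* of $L$. The first lemma applies a telescoping argument to random low sets.

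**Lemma 1.** *Fix a distribution on $u$-low sets and a power of two $t$. Let $L$ be a sample, and let $Z$ be the union of the cores of $t-1$ further independent samples. For all $F,T,\eta$,*
$$\mathbb E\,d_{\eta+\theta\log t}(F\cap L\mid T\cup Z)\le d_\eta(F\mid T)/t.$$

*Proof.* We first show that if $A_1\subseteq\mathrm{sp}_\theta(X)$, then
$$d_{\eta+\theta}(A_1\mid T)+d_{\eta+\theta}(A_2\mid T\cup X)\le d_\eta(A_1\cup A_2\mid T).\tag{6}$$
Let $Y_1$ and $Y_2$ attain the two surpluses on the left. By monotonicity and submodularity,
$$h(Y_2\mid T\cup X)\le h(Y_1\mid X)+h(Y_2\mid T\cup Y_1)\le\theta|Y_1|+h(Y_2\mid T\cup Y_1).$$
Since $h(Y_1\mid T)+h(Y_2\mid T\cup Y_1)=h(Y_1\cup Y_2\mid T)$, the left side of (6) is at most $h(Y_1\cup Y_2\mid T)-\eta|Y_1\cup Y_2|$. This proves (6).

Now draw $2s$ samples. Let $A_1$ and $A_2$ be the parts of $F$ covered by the first and last $s$ samples, and let $X$ be the union of the first $s$ cores. The sets $A_1$ and $A_2$ have the same law, so the first term of (6) has expectation at least that of the second. Hence
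$$\mathbb E\,d_{\eta+\theta}(A_2\mid T\cup X)\le\tfrac12\,\mathbb E\,d_\eta(A_1\cup A_2\mid T).$$
Apply this for $s=t/2,t/4,\dots,1$, each time conditioning on the cores already added. ∎

A *test* is a family of sets, which it is said to *accept*.

**Lemma 2.** *Suppose $S$ has at most $(r+1)^{r-1}$ given covers in the context $(T,\eta)$. Let $t$ be a power of two, and let $\mathcal L$ be a nonempty family of $u$-low subsets of $S$, each of size $z\ge1$. There are a test and a larger context $(T',\eta')$, with*
$$h(T')\le h(T)+Qtu,\qquad\eta'\le\eta+Q\theta\log t,$$
*that have the following properties.*

1. *Accepted sets are subsets of $S$ of size at most $z$. At least half the members of $\mathcal L$ contain an accepted set of size at least $z/2$.*
2. *For each given cover $(\rho_0,\Gamma_0)$, each accepted set $P$ has covers $(\rho_{k+1},\Gamma_{k+1})$ and $(\rho_k,\Gamma'_k)$ in the new context, for $0\le k\le r$, such that for $e\in P$*
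$$\Gamma_{k+1}(e)=\frac{12|S|}{\varepsilon^2tz}\,\Gamma_k(e),\qquad\Gamma'_k(e)\le\frac{\rho_k(e)}{\varepsilon t\,\rho_{k+1}(e)}\,\Gamma_k(e).\tag{7}$$

*The last bound is read as $\infty$ if $\rho_{k+1}(e)=0$.*

*Proof.* We describe one *refinement* of a cover $(\rho,\Gamma)$ of a set $S'\subseteq S$. Let $L$ be uniform in $\mathcal L$. By Lemma 1 and linearity of expectation, we can add $t-1$ fixed cores to $T$ and add $\theta\log t$ to $\eta$ so that
$$w(L):=\sum_F\frac{d(F\cap L)}{\Gamma_F}\qquad\text{satisfies}\qquad\mathbb E\,w(L)\le\frac1t.$$
Here $d$ denotes surplus in the enlarged context.

Draw independent samples $L_1,\dots,L_J$, where $J=\lceil3|S|/(\varepsilon^2z)\rceil$. Delete from $S'$ the items in no sample. Assign each remaining $e\in F$ to a sample $L_j\ni e$ that minimizes $d(F\cap L_j)$. The items of $F$ assigned to $L_j$ form a new piece, with
$$\rho^+=d(F\cap L_j),\qquad\Gamma^+=\frac{12|S|}{\varepsilon^2tz}\,\Gamma_F.$$
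With probability at least $2/3$ we have $\sum_jw(L_j)\le3J/t$, and then the new pieces form a cover.

Call $e\in F\cap L$ *bad for $L$* if no $L_j\ni e$ has $d(F\cap L_j)\le d(F\cap L)$. For a fixed $e$, this says that among the $J+1$ exchangeable sets, $L$ is the unique minimizer among those containing $e$. The probability of this is at most $1/(J+1)$. So the expected number of bad items is at most $\varepsilon^2z/3$.

We can therefore fix the samples so that the new pieces form a cover and $L$ has at most $\varepsilon^2z$ bad items on average. All but a $2\varepsilon$ fraction of $\mathcal L$ then has at most $\varepsilon z$ bad items and $w(L)\le1/(\varepsilon t)$.

For a subset $P$ of the remaining items, let $\mu_F(P)=\max_{e\in P\cap F}\rho^+(e)$, with the empty maximum equal to 0. Associate with this refinement the condition
$$\sum_F\frac{\mu_F(P)}{\Gamma_F}\le\frac1{\varepsilon t}.\tag{8}$$
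If $P\subseteq L$ has no bad item, the left side is at most $w(L)$. For any $P$ satisfying (8), the pieces $P\cap F$ with ranks $\rho_F$ and costs
$$\Gamma'_F=\frac{\rho_F\Gamma_F}{\varepsilon t\,\mu_F(P)}$$
form a cover, where $\Gamma'_F=\infty$ if $\mu_F(P)=0$.

Starting from $S'=S$, refine each given cover $r+1$ times in succession. There are at most $Q$ refinements in total. Accept $P$ if it lies in the final $S'$, has size at most $z$, and satisfies every condition (8). Property 2 follows from the construction. At least a $1-2\varepsilon Q=1/2$ fraction of $\mathcal L$ becomes accepted after deleting at most $Q\varepsilon z=z/4$ bad items. This proves Property 1. ∎

**The protocol.** Each bidder maintains *threads*. A thread has a *support* $S$, a context $(T,\eta)$, and covers of $S$. A thread *trims* a reservation $(P,q)$ of value $v$ as follows. If $v>v^*$, the thread stops. Otherwise it adds the set $Y$ of (5) to $T$ and takes $P\setminus\mathrm{sp}(T)$ as its support.

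Initially each bidder has one thread, with context $(\emptyset,0)$ and a cover whose only piece is $M$, of rank $a$ and cost $a$. This thread trims $(M,a/m)$, and the bidder's first message says whether it stopped. The planner grants this reservation to $\lfloor m/a\rfloor$ of the bidders that stopped, or to all of them if there are fewer. These reservations form the first *schedule*. Each round produces one more schedule in three steps.

*Step 1: messages.* Each thread posts its support. For each power of two $u$ with $1\le u\le v^*$, it also posts tests *of level $u$*, built with
$$t=a/(\omega u)\ge g.$$
For each size $z$, it applies Lemma 2 repeatedly, always from its current context and covers, to the $u$-low subsets of $S$ of size $z$ not yet handled. After at most $m+1$ tests, each such set has an accepted subset of at least half its size.

*Step 2: reservations.* The planner processes the threads in order. An item is *closed* once its rates in this round's schedule sum to at least $1/3$. Let $U$ be the items of the current thread's support that are not closed. If $U$ is empty, the thread is skipped.

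To *split $U$ at level $u$*, the planner repeatedly removes a set that is accepted by one of the thread's level-$u$ tests and contains at least a quarter of the remaining items. This either partitions $U$ into $O(\log m)$ accepted sets, or gets stuck at a nonempty remainder $U'$. In the second case, every $u$-low subset of $U'$ has fewer than $|U'|/2$ items.

Let $u\ge1$ be the least power of two for which $u>v^*$ or splitting succeeds. The thread's *witness* is a single item of $U$ if $u=1$, and otherwise the remainder at level $u/2$. The planner reserves the witness. If $u\le v^*$, it also reserves each set of the partition. Every such set $P$ is reserved at rate
$$\tfrac13\min\{1,\,gu/|P|\}.$$
A thread adds at most $2/3$ to any item, so no item's total rate exceeds 1.

*Step 3: new threads.* Step 2 is deterministic, so the bidders can reproduce it. Each reserved set $P$ of a partition starts a new thread, and the old threads end. The new thread takes the context and the covers $(\rho_k,\Gamma'_k)$ supplied by the test that accepted $P$. It then trims its reservation. Threads created after the last round are used only in the analysis.

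Finally, the planner picks one of the $r+1$ schedules uniformly at random. Independently for each item, it assigns the item to at most one reservation, with probabilities given by the rates.

The number of covers per thread grows by a factor $r+1$ per round, so Lemma 2 always applies. Each bidder has $O(\log^rm)$ threads and reservations in total. Every context satisfies
$$\eta\le rQ\theta\log m\le1/4,\qquad h(T)=O(a/\omega).\tag{9}$$
A test is described by a set, a size bound and at most $Q$ conditions (8). Each coefficient results from a bounded number of arithmetic operations on rationals with $O(b+\log m)$ bits. So the messages have polynomial length.

**Lemma 3.** *If $S_0$ is the support of a thread created after the last round, then $|O\cap S_0|=O(a/\omega)$ for every free set $O$.*

*Proof.* We may assume $|S_0|\ge a/\omega$. We show that each $e\in S_0$ has cost at most $a/\omega$ in one of the thread's at most $Q$ covers. The lemma then follows from (3) and (9). Suppose that some $e\in S_0$ has larger cost in all of them.

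Let $S_j$ be the support of the ancestor thread when $j$ rounds remain. For $j\ge1$, let $u_j,t_j,z_j$ be the parameters of the test that created the next thread, and let $P_j$ be the accepted set. If $|P_j|\le gu_j$, then (5) gives $|S_{j-1}|\le18v^*<a/\omega$, contrary to our assumption. So $|P_j|>gu_j$, and (5) gives
$$|S_{j-1}|\le\frac{18v^*z_j}{gu_j}=\frac{18t_jz_j}{g^2},\qquad|S_r|\le\frac{6m}{\omega g}.$$
Put
$$\delta_j=\log\frac{12|S_j|}{\varepsilon^2t_jz_j},\qquad D_j=\delta_1+\dots+\delta_j,\qquad G=\log(\varepsilon g).$$
The support sizes telescope, so
$$2^{D_r}\le\Big(\frac{216}{\varepsilon^2g^2}\Big)^r\frac{|S_r|}{|S_0|}=O\Big(\frac{m}{a\,g^{2r+1}}\Big).\tag{10}$$

For any cover in the history of the thread, define
$$\tau=\log(4\rho(e)),\qquad\xi=\log(\omega\Gamma(e)/a).$$
The item $e$ is outside the span of the final $T$, which contains all earlier ones. With (9), this gives $\rho(e)>1/4$, so $\tau\ge0$ in every such cover. In the final covers we also have $\xi\ge0$.

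Take a cover held when $j$ rounds remain ($k=0$), or its $k$-th refinement from Lemma 2. We claim that for integers $0\le p\le r+1-k$,
$$j\tau+\frac{p(p-1)}{j+1}D_j\ \ge\ p\,(jG-\xi).\tag{11}$$
We use induction on $j+p$. The case $j=0$ follows from $\xi\ge0$, and the case $p=0$ from $\tau\ge0$.

For $j,p\ge1$, let $y=\log(\rho_k(e)/\rho_{k+1}(e))$. The cover $(\rho_k,\Gamma'_k)$ is held when $j-1$ rounds remain. It has the same $\tau$, and by (7) and $t_j\ge g$ its second parameter is at most $\xi+y-G$. The hypothesis for $(j-1,p)$ gives
$$(j-1)\tau+\frac{p(p-1)}{j}D_{j-1}\ge p\,(jG-\xi-y).\tag{12}$$
The next refinement has parameters $\tau-y$ and $\xi+\delta_j$. The hypothesis for $(j,p-1)$ gives
$$j(\tau-y)+\frac{(p-1)(p-2)}{j+1}D_j\ge(p-1)(jG-\xi-\delta_j).\tag{13}$$
Add $j$ times (12) to $p$ times (13). The terms in $y$ cancel. Since $D_{j-1}+\delta_j=D_j$, the result is $j+p-1$ times (11). This proves the claim.

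The initial cover has $\tau=\log(4a)$ and $\xi=\log\omega$. With $j=r$ and $p=r+1$, (11) gives $\tau+D_r\ge(r+1)G-2\xi$, that is,
$$4a\,2^{D_r}\ge(\varepsilon g)^{r+1}/\omega^2.$$
By (10), $g^{3r+2}=O(\omega^2m)$, with a constant depending only on $r$. This contradicts the choice of $c_2$. ∎

**The welfare.** We first check that the witness reservation of a thread with level $u$ has value $v\ge u/6$. If $u=1$, this holds because each item of a support has value above $1/2$.

Otherwise the witness is a remainder $U'$ from level $u/2$. It is not itself $(u/2)$-low, so $h(U')>u/2$. If its rate is $1/3$, then (4) gives $v\ge u/6$. If its rate is $gu/(3|U'|)$, suppose that $v<u/6$. With probability at least $2/3$, the sample $X$ has $h(X)\le u/2$. In that event, more than half of $U'$ lies outside $\mathrm{sp}_\theta(X)$. Then (4) gives $v\ge g\theta u/9\ge u/6$, a contradiction.

Let $W$ be the total value of the reservations in all schedules. A thread with level $u$ adds total rate $O(gu\log m)$. So the number of closed items, summed over rounds, is $O(gW\log m)$. We divide the winners into three classes.

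- *Winners that stopped initially.* Since $|I|\le\lfloor m/a\rfloor$, the first schedule has at least as many reservations as there are such winners. So there are at most $W/v^*$ of them.
- *Other winners with a reservation of value at least $v^*/6$.* There are at most $6W/v^*$ of these.
- *The remaining winners.* None of their threads stops while trimming or has level above $v^*$. So each item of $O_i$ is closed in some round, lies in $\mathrm{sp}(T)$ for some thread, or survives in a final support. By (2), (9) and Lemma 3, the last two cases account for $O((a/\omega)\log^rm)\le a/2$ items when $c_1$ is large. Hence at least $a/2$ items of $O_i$ are closed in some round.

The sets $O_i$ are disjoint, so
$$a|I|\le7\omega gW+O(gW\log m)=O(\omega gW).$$
A bidder's value is at least the average of the values of what its $O(\log^rm)$ reservations receive. So the expected welfare under the $h_i$ is $\Omega(W/\log^rm)$. Including the choice of copy and the initial grouping gives a loss of $O(\omega g\log^{r+4}m)$ from the correct copy alone.

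To obtain the stated logarithmic factor, apply the same bound to every copy $(\sigma,a)$ consistent with $V$, each with its own set of winners $I_{\sigma,a}$. The grouping gives $\sum_{\sigma,a}\sigma a|I_{\sigma,a}|\ge\mathrm{OPT}/8$. A uniformly random copy therefore loses
$$O(\omega g\log^{r+2}m)=O\big(m^{1/(3r+2)}\log^{2r+3}m\big).\qquad∎$$

## V. Limits on Efficiency

This section constructs matroid rank valuations on which every protocol with few rounds performs poorly. Its notation is independent of Section IV.

### A. Preliminaries

Let $g\ge2$, $k\ge22$ and $m'\ge1$ be integers with $2m'\le2^{k/3}$, and put $K=2^k$. The *frame* is $[g^3]\times[2m']$. For a subset $S$ of the frame, $S_\beta\subseteq[2m']$ denotes its part in *block* $\beta\in[g^3]$. The Appendix shows that there are sets $A_j\subseteq[g^3]$ of size $g$ and $B_j\subseteq[2m']$ of size $m'$, for $j\in[K]$, such that:

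- **(A)** $g|J|-|\bigcup_{j\in J}A_j|\le k|J|$ whenever $|J|\le2g$;
- **(B)** every set of $2k$ points lies in fewer than $k$ of the $B_j$.

### B. Result

**Theorem 2.** *There is an absolute constant $C$ such that every $r$-round protocol $\Pi$ with $\ell$-bit messages satisfies*
$$\gamma(\Pi)\le\frac{C\,r\log^4(m\ell)}{m^{1/(4r+1)}}.$$
*This holds even with at most $m$ bidders, all of whom have matroid rank valuations.*

Here $r$ may grow with $m$. With polynomial messages, a polylogarithmic approximation ratio thus requires $\Omega(\log m/\log\log m)$ rounds. The protocol of [6] attains such a ratio in $O(\log m/\log\log m)$ rounds.

### C. The Embedding Property

The XOS lower bounds hide a relevant valuation among many decoys by taking their maximum, which destroys submodularity. The next lemma replaces that operation. Its second step adapts the truncated construction of Balcan and Harvey [3].

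**Lemma 4.** *For $j\in[K]$ and $\beta\in A_j$, let $f_{j,\beta}$ be a matroid rank function on $B_j$ of rank at most an integer $\rho\ge1$. There is a matroid rank function $f$ on the frame, of rank at most $g\rho$, such that for every $j$:*

1. *For all $S$,*
$$f(S)\le9k^4\rho+|S\setminus(A_j\times B_j)|+\sum_{\beta\in A_j}f_{j,\beta}(S_\beta\cap B_j).$$
2. *If $R\subseteq A_j\times B_j$ and each $R_\beta$ is free for $f_{j,\beta}$, then $R$ is free for $f$.*

*Proof.* *Step 1: one block.* Fix $\beta$. For each $j$ with $\beta\in A_j$, add a set $H_{j,\beta}$ of $2k$ new elements to the block. Define
$$\delta_j(S)=\begin{cases}\rho-f_{j,\beta}(S\cap B_j)&\text{if }S\subseteq B_j\cup H_{j,\beta},\\0&\text{otherwise.}\end{cases}$$
The function $\rho-\delta_j$ is the truncation at $\rho$ of $f_{j,\beta}(S\cap B_j)+\rho|S\setminus(B_j\cup H_{j,\beta})|$. So $\delta_j$ is nonincreasing and supermodular. Let
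$$E(S)=\min\Big\{k\rho,\sum_j\delta_j(S)\Big\},\qquad\phi_\beta(S)=k\rho\sum_{0\le s<|S|}\max\{2k-s,0\}+E(\emptyset)-E(S).$$
This function is normalized, monotone, integer-valued and at most $\Lambda:=3k^3\rho$.

For submodularity, compare the marginals of $x$ at $S$ and at $S\cup\{y\}$, for distinct $x,y\notin S$. If $|S|\ge2k$, then (B) gives $E=\sum_j\delta_j$ on all supersets of $S$, and the inequality follows. If $|S|<2k$, the marginal of the first term falls by $k\rho$, while that of $-E$ rises by at most $k\rho$.

On supersets of $H_{j,\beta}$ the first term is constant and only $\delta_j$ can be nonzero. Therefore
$$\phi_\beta(X)\ge\phi_\beta(X\mid H_{j,\beta})=f_{j,\beta}(X)\qquad\text{for }X\subseteq B_j.\tag{14}$$

*Step 2: all blocks.* Let $\Phi$ be the direct sum of the $\phi_\beta$. Put $H_j=\bigcup_{\beta\in A_j}H_{j,\beta}$ and $H_J=\bigcup_{j\in J}H_j$. For $S$ in the frame and $J\subseteq[K]$, define
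$$G(S,J)=\Phi(S\cup H_J)-\sum_{j\in J}\Phi(H_j)+3k\Lambda|J|.$$
This is submodular in the pair $(S,J)$ and monotone in $S$. A block used by $c\ge1$ members of $J$ contributes at most $(c-1)\Lambda$ to $\sum_{j\in J}\Phi(H_j)-\Phi(H_J)$. So (A) gives
$$G(S,J)\ge\Phi(S\mid H_J)+2k\Lambda|J|\qquad\text{for }|J|\le2g.\tag{15}$$

Let $F(S)=\min\{g\rho,\ \min_{|J|\le g}G(S,J)\}$. It is normalized, monotone and integer-valued. If $F(S)$ or $F(S')$ equals $g\rho$, the submodular inequality for $S,S'$ follows from monotonicity. Otherwise take minimizers $J,J'$. Then
$$F(S)+F(S')\ge G(S\cup S',J\cup J')+G(S\cap S',J\cap J')\ge F(S\cup S')+F(S\cap S').$$
When $|J\cup J'|>g$, the last step uses (15), which gives $G(S\cup S',J\cup J')\ge g\rho$.

Let $f$ be obtained from $F$ by (1). For $S\subseteq A_j\times B_j$, (14) gives
$$F(S)\le G(S,\{j\})=9k^4\rho+\sum_{\beta\in A_j}f_{j,\beta}(S_\beta).$$
Property 1 follows.

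For Property 2, let $X\subseteq R$. Then $|X|\le g\rho$, and $G(X,\emptyset)\ge|X|$ by (14). If $1\le|J|\le g$, apply (A) to $J\cup\{j\}$. At most $2k|J|$ blocks of $A_j$ are used by $J\setminus\{j\}$, and each holds at most $\rho$ elements of $X$. By (14), every other block contributes at least $|X_\beta|$ to $\Phi(X\mid H_J)$. So (15) gives $G(X,J)\ge|X|$. Thus $F(X)\ge|X|$ for all $X\subseteq R$, and $R$ is free. ∎

### D. Proof for Theorem 2

We use the round elimination scheme of [1], [2]. Put
$$g=\lfloor m^{1/(4r+1)}/2\rfloor,\qquad k=22+\lceil3\log(m\ell)\rceil.$$
The theorem is trivial unless $g\ge\max\{2,r\}$. For $0\le s\le r$ we define a distribution $\mathcal D_s$ on markets with
$$n_s=g(2g^3)^s\ \text{ bidders},\qquad m_s=g\big(2g^3(g+1)\big)^s\ \text{ items}.$$
Every valuation will have rank at most $g^s$, and the optimal welfare will be $N_s=n_sg^s$. We have $n_r\le m_r\le m$, and extra items are given no value.

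In $\mathcal D_0$, a uniformly random matching gives each of $g$ bidders one item of value 1.

For $\mathcal D_s$, use the frame with $m'=m_{s-1}$ and divide the bidders into $2g^3$ groups of size $n_{s-1}$. Choose $j^*\in[K]$ uniformly. Each group $p$ receives an injection $\lambda_p$ from the frame to the items. The injections are uniform subject to agreeing outside $A_{j^*}\times B_{j^*}$ and having disjoint images on it. The value of $m_s$ leaves enough items for this. By symmetry, each single $\lambda_p$ is independent of $j^*$.

For each group $p$ and each $\beta\in A_{j^*}$, draw an independent *inner market* from $\mathcal D_{s-1}$ on $B_{j^*}$. The $i$-th bidder of the group takes $f_{j^*,\beta}$ from this market. Its *decoys* $f_{j,\beta}$, for $j\ne j^*$, are drawn independently from the law of the $i$-th valuation in $\mathcal D_{s-1}$. Its valuation is given by Lemma 4 with $\rho=g^{s-1}$, placed on the items by $\lambda_p$. By Property 2 and induction, the optimal welfare is $N_s$.

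Let $V_sN_s$ be the largest expected welfare of an $s$-round protocol on $\mathcal D_s$. It suffices to consider deterministic protocols. Clearly $V_0=1/g$.

The groups share at most $2g^3m_{s-1}=(1+1/g)^{s-1}N_s/g\le3N_s/g$ items. By Property 1, every allocation has welfare at most
$$(9k^4+3)N_s/g+\text{the total welfare it induces in the inner markets}.\tag{16}$$

Fix an $s$-round protocol and a group $p$. Let $Z$ consist of $j^*$ and all the injections. For bidder $i$ of the group, let $Y_{i,j}=(f_{j,\beta})_{\beta\in A_j}$, and let $C_i$ be its first message. The $K$ tuples $Y_{i,j}$ are mutually independent and independent of $Z$. The message $C_i$ is a function of these tuples and $\lambda_p$, and $\lambda_p$ is independent of $j^*$. By the chain rule for mutual information [5],
$$I(C_i;Y_{i,j^*}\mid Z)=\frac1K\sum_jI(C_i;Y_{i,j}\mid\lambda_p)\le\frac\ell K.$$
Let $Y=(Y_{i,j^*})_i$ and $\mathbf C=(C_i)_i$. Given $Y$ and $Z$, the messages are independent, and $C_i$ depends on $Y$ only through $Y_{i,j^*}$. Subadditivity of entropy gives
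$$I(\mathbf C;Y\mid Z)\le n_{s-1}\ell/K\le1/g^2.\tag{17}$$

Fix $c\in[g]$, and let $X$ be the $c$-th inner market of group $p$. Let $R$ consist of $Z$, $\mathbf C$, the other inner markets of the group, and all inputs of other groups. Those inputs are independent of group $p$'s given $Z$, and the inner markets are independent of each other and of $Z$. So (17) gives $I(X;R)\le1/g^2$. By Pinsker's inequality, the law of $(X,R)$ is within total variation distance $1/g$ of the product of its marginals.

Given $(X,R)$, the decoys of different bidders in the group are independent. The conditional law of bidder $i$'s decoys depends only on $R$ and its own valuation $X_i$. This yields an $(s-1)$-round protocol for $X$:

1. Draw $R$ publicly, independently of $X$.
2. Each bidder draws its decoys from their conditional law given $(X_i,R)$, choosing arbitrarily if that law is undefined.
3. Run the original protocol from its second round, simulating the other groups publicly, and output the allocation induced on $X$.

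Welfare in $X$ is at most $N_{s-1}$. So the original protocol obtains expected welfare at most $(V_{s-1}+1/g)N_{s-1}$ in each inner market. There are $2g^4$ inner markets and $N_s=2g^4N_{s-1}$, so (16) gives
$$V_s\le V_{s-1}+(9k^4+4)/g.$$
Hence $\gamma(\Pi)\le V_r\le11rk^4/g$. Since $g\ge m^{1/(4r+1)}/4$, the theorem follows. ∎

## VI. Conclusion

For submodular bidders and a fixed number $r$ of rounds, the best approximation ratio lies between $m^{1/(4r+1)}$ and $m^{1/(3r+2)}$, up to logarithmic factors. Submodularity therefore gives a polynomial advantage over XOS valuations at every fixed number of rounds. It does not change the order of the number of rounds needed for a polylogarithmic ratio.

The exact exponent for $r\ge2$ remains open. For two rounds it lies between $1/9$ and $1/8$. Our bidders also use exponential computation and are assumed to be cooperative. It would be of interest to know how much of Theorem 1 survives with efficient computation or strategic bidders.

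## Appendix

### A. Proof for Properties (A) and (B)

For (A), divide $[g^3]$ into $g$ columns of size $g^2$. Let each $A_j$ take one uniformly random element from each column, independently. Fix $J$ of size $s$ with $1\le s\le2g$, and reveal its $gs$ choices in order. Each repeats an earlier choice with conditional probability at most $2/g$. The probability of at least $ks$ repeats is therefore at most
$$\binom{gs}{ks}(2/g)^{ks}\le(2e/k)^{ks}\le4^{-ks}.$$
There are at most $2^{ks}$ such sets $J$, and $\sum_{s\ge1}2^{-ks}<1$. So some choice satisfies (A).

For (B), let the $B_j$ be independent uniform $m'$-subsets of $[2m']$. A fixed set of $2k$ points lies in a given $B_j$ with probability at most $2^{-2k}$. So (B) fails with probability at most
$$(2m')^{2k}K^k2^{-2k^2}\le2^{-k^2/3}<1.\qquad∎$$
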